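\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\rk}{{\rm rk}}
\newcommand{\im}{{\rm im}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\End}{{\rm End}}
\newcommand{\CG}{{\rm CG}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\Cb}{{\mathbb C}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Zb}{{\mathbb Z}}

\begin{document}

\title{Amenable continuous factors}
\author{Claude}
\date{Autonomous unpublished manuscript}


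\begin{abstract}
We prove a counterpart, for von Neumann's continuous rings, of Connes' theorem on the uniqueness of the amenable ${\rm II}_1$ factor. Over any field $K$, a continuous factor with center $K$ is isomorphic to the rank completion of $\varinjlim M_{2^n}(K)$ if and only if it satisfies a F{\o}lner condition. This solves the isomorphism problem for the continuous geometries over countably generated amenable division rings: the center is a complete invariant. It also shows that the continuous ring of a countable amenable ICC group is either simple Artinian or isomorphic to the rank completion of $\varinjlim M_{2^n}(\Cb)$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{S-introduction}

In 1936 von Neumann attached to every division ring $D$ a continuous geometry $\CG(D)$, a limit of the finite-dimensional projective geometries over $D$ \cite{vN36}. It is the lattice of principal right ideals of the ring $\cM_D$ obtained by completing $\varinjlim M_{2^n}(D)$ in the rank metric. The rings $\cM_D$ are the basic examples of continuous factors, i.e.\ of simple non-Artinian regular rings which are complete in a rank metric. The problem of deciding when two of these objects are isomorphic goes back to von Neumann. The center of $D$ is an invariant (see \cite{vN58, Goodearl78}), whereas the choice of the matrix sizes $2^n$ is immaterial \cite{Halperin}. Some information about $D$ is lost, since the real numbers and the quaternions give the same geometry \cite{Birkhoff}. As far as we know, it has remained open whether $\CG(D)$ distinguishes $D$ from its center even when $D$ is the first Weyl skew field.

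For ${\rm II}_1$ factors there are two uniqueness theorems. Murray and von Neumann showed that there is only one separable approximately finite-dimensional ${\rm II}_1$ factor \cite{MvN}, and Connes showed that amenability implies approximate finite-dimensionality \cite{Connes}. Ara and Claramunt proved the counterpart of the first theorem for continuous factors \cite{AC18}; see \cite{Jiang} for a recent extension. In the direction of the second, Elek embedded amenable skew fields over $K$ into $\cM_K$, and the regular closures of complex group algebras of amenable groups into $\cM_\Cb$ \cite{Elek13, Elek17}. Bachner proved that the linear sofic representations of a finitely generated amenable domain are all conjugate \cite{Bachner}. These results produce matrix models outside the given ring. Isomorphisms with $\cM_K$ require matrix algebras inside it, and these have been obtained from Rokhlin towers, for the lamplighter groups $(\Zb/2\Zb)\wr H$ with $H$ amenable \cite{Elek16} and for crossed products of Cantor systems \cite{AC20}.

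Here we establish the counterpart of Connes' theorem, over an arbitrary field. Let $Q$ be a continuous factor with center $K$. We call a finite-dimensional subspace $F$ of $Q$ balanced if each subspace $G$ of $F$ generates a right ideal of dimension at least $\dim_KG/\dim_KF$. We call $Q$ amenable if some generating set of $Q$ has a F{\o}lner sequence of balanced subspaces (Definition~\ref{D-amenable}). Our main result says that $Q$ is amenable if and only if $Q\cong \cM_K$ (Theorem~\ref{T-main}).

The balance condition comes for free in the two situations of most interest. The first is that of division rings. If $D$ is amenable and countably generated over its center $K$, then $\cM_D\cong \cM_K$ (Theorem~\ref{T-division}). Hence two such division rings have isomorphic continuous geometries exactly when their centers are isomorphic (Corollary~\ref{C-geometry}). This applies to the division rings of fractions of all finitely generated domains of subexponential growth, and of the group algebras of all countable torsion-free solvable groups. For instance, all the complex Weyl skew fields have the continuous geometry $\CG(\Cb)$. We do not treat the isomorphism problem for nonamenable division rings (see Question~\ref{Q-converse}).

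The second situation concerns the continuous ring $c(\Gamma)$ of a countable group $\Gamma$, which is the rank completion of the $*$-regular closure of $\Cb\Gamma$ \cite{LS, Elek16}. If $\Gamma$ is amenable and ICC, then $c(\Gamma)$ is either simple Artinian or isomorphic to $\cM_\Cb$. The latter happens whenever the finite subgroups of $\Gamma$ have unbounded orders (Theorem~\ref{T-group}). This extends Elek's theorem from lamplighter groups to all such groups.

The main tool is a tiling theorem: for any balanced $F$, all but an arbitrarily small part of $Q$ has the form $F\otimes_KE$ for a right ideal $E$ (Theorem~\ref{T-tiling}). Linear tilings of finite-dimensional spaces were used in \cite{Elek17, Bachner}. In our setting the tiles have to be independent over $Q$ instead of over $K$, and $F$ may contain elements of very small rank, so that tiles cannot be added greedily. As in Popa's proof of Connes' theorem \cite{Popa}, we combine a local statement with a maximality argument. The local statement is a continuous version of Amitsur's lemma on locally linearly dependent operators \cite{Amitsur, BS}. The maximality argument keeps track of tight subspaces, in the manner of the Halmos--Vaughan proof of the marriage theorem \cite{HV}.

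Section~\ref{S-prelim} contains the background on continuous factors and amenable algebras. The tiling theorem is proved in Section~\ref{S-tiling} and the uniqueness theorem in Section~\ref{S-main}. Division rings and groups are the subjects of Sections~\ref{S-division} and \ref{S-group} respectively.

\section{Preliminaries} \label{S-prelim}

This section fixes the notation and records the known results which we shall use. Rings, subalgebras and homomorphisms are unital, and modules are right modules unless we say otherwise. For subsets $X, Y$ of a ring, $XY$ denotes the additive group generated by the products $xy$ with $x\in X$ and $y\in Y$.

\subsection{Continuous factors} \label{SS-factor}

Our references for this subsection are \cite{vN60} and \cite[Chapters 16, 19 and 21]{Goodearl}.

A ring $Q$ is {\it regular} if $x\in xQx$ for all $x\in Q$. Over such a ring, the kernel, image and cokernel of a homomorphism between finitely generated projective modules are again finitely generated projective. In particular, finitely generated submodules of these modules are direct summands, and the principal right ideals of $Q$ form a lattice $\cL(Q)$ under sum and intersection.

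A {\it rank function} on a regular ring $Q$ is a map $\rk: Q\rightarrow [0, 1]$, vanishing only at $0$, such that $\rk(1)=1$, $\rk(xy)\le \min(\rk(x), \rk(y))$, and $\rk(e+f)=\rk(e)+\rk(f)$ for orthogonal idempotents $e, f$. Then $\rk(x-y)$ is a metric, to which all topological terms will refer, and
\begin{align} \label{E-product}
\rk(xy-x'y')\le \rk(x-x')+\rk(y-y').
\end{align}
The completion of $Q$ is again regular. If $Q$ is complete and its center is a field, then $Q$ is simple.

A {\it continuous factor} is a simple regular ring which is complete with respect to a rank function and is not Artinian. Equivalently, it is a simple regular left and right self-injective ring of type ${\rm II}_f$. Its rank function is unique, and its center is a field.

\begin{proposition} \label{P-dimension}
Let $Q$ be a continuous factor. There is a function $\dim_Q$ on the finitely generated projective $Q$-modules, additive on direct sums and satisfying $\dim_Q(xQ)=\rk(x)$, with the following properties:
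\begin{enumerate}
\item The range of $\dim_Q$ is $[0, \infty)$.
\item One has $\dim_QP\le \dim_QP'$ if and only if $P$ embeds into $P'$, and $\dim_QP=\dim_QP'$ if and only if $P\cong P'$.
\item Every chain $\{E_i\}$ in $\cL(Q)$ has a supremum $E$ in $\cL(Q)$, and $\dim_QE=\sup_i\dim_QE_i$.
\end{enumerate}
\end{proposition}

The center will enter our arguments through the following classical fact.

\begin{lemma} \label{L-density}
Let $Q$ be a simple ring with center $K$, and let $x_1, \dots, x_d\in Q$ be linearly independent over $K$. If $y_1, \dots, y_d\in Q$ satisfy $\sum_ix_iqy_i=0$ for all $q\in Q$, then $y_1=\dots=y_d=0$.
\end{lemma}
\begin{proof} The left $Q\otimes_KQ^{\rm op}$-module $Q$ is simple and has endomorphism ring $K$. Fix $j$. By the Jacobson density theorem there are finitely many $a_l, b_l\in Q$ with $\sum_la_lx_ib_l=\delta_{ij}$ for all $i$. Then $y_j=\sum_la_l\sum_ix_ib_ly_i=0$.
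\end{proof}

\subsection{Von Neumann's continuous rings} \label{SS-MD}

Let $D$ be a division ring. The embeddings $M_{2^n}(D)\rightarrow M_{2^{n+1}}(D)$ given by $x\mapsto {\rm diag}(x, x)$ preserve the normalized rank. The completion $\cM_D$ of their direct limit is a continuous factor \cite{Halperin, AC18}, and $\CG(D)=\cL(\cM_D)$.

We shall use the following part of the theorem of Ara and Claramunt \cite[Theorem 2.2]{AC18}.

\begin{theorem} \label{T-AC}
Let $Q$ be a continuous factor which is an algebra over a field $K$ and has a dense subalgebra of countable dimension. Assume that for any $x_1, \dots, x_m\in Q$ and $\varepsilon>0$ there are a subalgebra $N$ of $Q$, isomorphic to a full matrix algebra over $K$, and $y_1, \dots, y_m\in N$ with $\rk(x_i-y_i)<\varepsilon$ for all $i$. Then $Q\cong \cM_K$ as $K$-algebras.
\end{theorem}

The next lemma is known (see \cite{vN58, Goodearl78}), and has a short direct proof.

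\begin{lemma} \label{L-center}
The center of $\cM_D$ is the center $K$ of $D$.
\end{lemma}
\begin{proof} Clearly $K$ is central in $\cM_D$. Let $z\in \cM_D$ be central and let $0<\varepsilon\le 1/18$. Take a power $n\ge 4$ of $2$ and $x\in M_n(D)$ with $\rk(z-x)<\varepsilon$. Then $\rk(yx-xy)<2\varepsilon$ for all $y\in M_n(D)$.

Choose $v_1, \dots, v_k$ in the right vector space $D^n$, with $k$ maximal, such that $v_1, xv_1, \dots, v_k, xv_k$ are linearly independent. Let $U$ be the span of these $2k$ vectors and let $W$ be a complement of $U$. There is a matrix $y$ with $yv_i=0$ and $yxv_i=v_i$ for all $i$. Then $(yx-xy)v_i=v_i$, whence $k<2\varepsilon n$. In particular $\dim_DW\ge 2$.

By maximality, $xv\in vD+U$ for every $v\in W$. Thus the compression of $x$ to $W$ preserves every line, and so it is multiplication by some $\lambda\in K$. Then $(x-\lambda)W\subseteq U$, whence $\rk(x-\lambda)\le 4k/n$ and $\rk(z-\lambda)<9\varepsilon\le 1/2$. Distinct elements of $K$ are at distance $1$, so $\lambda$ does not depend on $\varepsilon$. Therefore $z=\lambda$.
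\end{proof}

\subsection{Amenable algebras} \label{SS-amenable}

Let $A$ be an algebra over a field $k$. For $a\in A$ and a nonzero finite-dimensional subspace $F$ of $A$, put
$$\partial(a, F)=\frac{\dim_k((aF+F)/F)}{\dim_kF}.$$
This vanishes for $a\in k$. Both $\partial(a+b, F)$ and $\partial(ab, F)$ are at most $\partial(a, F)+\partial(b, F)$, and $\partial(a^{-1}, F)=\partial(a, F)$ for invertible $a$. Hence we have the following.

\begin{lemma} \label{L-Folner}
For any sequence $\{F_n\}$ of nonzero finite-dimensional subspaces of $A$, the elements $a$ with $\partial(a, F_n)\to 0$ form a subalgebra, which contains the inverse of each of its elements that is invertible in $A$.
\end{lemma}

A domain $A$ is {\it amenable over $k$} if for every finite $\Sigma\subseteq A$ and $\varepsilon>0$ there is a nonzero finite-dimensional subspace $F$ with $\dim_k(F+\Sigma F)\le (1+\varepsilon)\dim_kF$ (see \cite{Elek06}). We say that a division ring is {\it amenable} if it is amenable over some subfield of its center.

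\section{Tilings by balanced subspaces} \label{S-tiling}

In this section we prove the tiling theorem, Theorem~\ref{T-tiling}. We fix a continuous factor $Q$ with center $K$. Subspaces are always $K$-linear subspaces.

\begin{definition} \label{D-balanced}
A nonzero finite-dimensional subspace $F$ of $Q$ is {\it balanced} if
$$\dim_Q(GQ)\ge \frac{\dim_KG}{\dim_KF}$$
for every subspace $G$ of $F$.
\end{definition}

\begin{example} \label{E-invertible}
If all nonzero elements of $F$ are invertible, then $GQ=Q$ for each nonzero subspace $G$ of $F$. Thus $F$ is balanced.
\end{example}

\begin{example} \label{E-column}
Let $D$ be a division ring with center $K$, let $Q=\cM_D$, and let $F$ be a nonzero finite-dimensional subspace of $D$. For a power $n$ of $2$, denote by $F^{(n)}$ the space of matrices in $M_n(D)$ whose first column has entries in $F$ and whose other columns vanish. Then $F^{(n)}$ is balanced.

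Indeed, view a subspace $G$ of $F^{(n)}$ as a set of columns, and let $r$ be the dimension of its right $D$-linear span $V\subseteq D^n$. The right ideal $GM_n(D)$ consists of the matrices with all columns in $V$, so $\dim_Q(GQ)=r/n$. The projection onto some set of $r$ coordinates is injective on $V$, and it maps $G$ into $F^r$. Hence $\dim_KG\le r\dim_KF=(r/n)\dim_KF^{(n)}$.
\end{example}

\begin{theorem} \label{T-tiling}
Let $F$ be a balanced subspace of $Q$ of dimension $d$, and let $0<\varepsilon<1$. Then there is some $E\in \cL(Q)$ with $\dim_QE=(1-\varepsilon)/d$ such that the multiplication map $F\otimes_KE\rightarrow Q$ is injective.
\end{theorem}

Note that the hypothesis is necessary: the conclusion gives $\dim_Q(GQ)\ge \dim_Q(GE)=(1-\varepsilon)\dim_KG/d$ for every subspace $G$ of $F$. We first find tiles of some positive size.

\begin{lemma} \label{L-local}
For every nonzero finite-dimensional subspace $X$ of $Q$ there is a nonzero $E\in \cL(Q)$ such that the multiplication map $X\otimes_KE\rightarrow Q$ is injective.
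\end{lemma}
\begin{proof} Let $x_1, \dots, x_d$ be a basis of $X$. We use induction on $d$. For $d=1$ take a complement of the right annihilator of $x_1$.

Let $d\ge 2$, and suppose that the lemma fails for $X$. By the induction hypothesis there is a nonzero $E_0\in \cL(Q)$ such that the map $\mu: E_0^{d-1}\rightarrow Q$ sending $(y_i)$ to $\sum_{i<d}x_iy_i$ is injective. Choose a nonzero idempotent $e\in Q$ with
$$(2(d-1)^2+1)\rk(e)\le \dim_QE_0.$$
We identify $Qe$ with ${\rm Hom}_Q(eQ, Q)$. For $v\in Qe$ define
$$\mu_v: (eQ)^{d-1}\rightarrow Q, \qquad \mu_v(y_1, \dots, y_{d-1})=\sum_{i<d}x_ivy_i.$$
This is additive in $v$. For $U\in \cL(Q)$, say that $v$ is {\it free over $U$} if $\mu_v^{-1}(U)=0$. Say that $v$ is {\it free} if it is free over $0$. A free $v$ is injective on $eQ$.

\smallskip
{\it Step 1. If $\dim_QU\le 2(d-1)\rk(e)$, then some $v\in Qe$ is free over $U$.}

The module $\mu^{-1}(U)$ is finitely generated and has dimension at most $\dim_QU$. Let $E_1\subseteq E_0$ be the sum of its $d-1$ coordinate projections, and write $E_0=E_1\oplus E_2$. Then $\dim_QE_1\le 2(d-1)^2\rk(e)$, so $\dim_QE_2\ge \rk(e)$. Take an embedding $v: eQ\rightarrow E_2$. If $\mu_v(y_1, \dots, y_{d-1})\in U$, then each $vy_i$ lies in $E_1\cap E_2=0$. Thus $v$ is free over $U$.

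\smallskip
{\it Step 2. For each free $v$ there is a unique homomorphism $\theta(v): eQ\rightarrow (eQ)^{d-1}$ with $x_dv=\mu_v\theta(v)$.}

The module $Z=\{y\in eQ: x_dvy\in \im(\mu_v)\}$ is the kernel of a homomorphism $eQ\rightarrow Q/\im(\mu_v)$, so we can write $eQ=Z\oplus Z'$. Suppose that $\sum_{i\le d}x_ivy_i=0$ with all $y_i\in Z'$. Then $y_d\in Z\cap Z'=0$, and the other $y_i$ vanish because $v$ is free. Thus $X\otimes_KvZ'\rightarrow Q$ is injective. As the lemma fails for $X$, we get $Z'=0$. Hence $x_dv$ takes values in $\im(\mu_v)$, and the assertion follows from the injectivity of $\mu_v$.

\smallskip
{\it Step 3. Fix a free $v$ and put $\theta=\theta(v)$. Then $x_dw=\mu_w\theta$ for all $w\in Qe$.}

Put $U=\im(\mu_v)+\im(\mu_w)$. Let $u\in Qe$ be free over $U$. Then $u+v$ and $u+w$ are also free over $U$. With $\theta'=\theta(u+v)$ we have
$$\mu_u\theta(u)+\mu_v\theta=x_d(u+v)=\mu_u\theta'+\mu_v\theta'.$$
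Thus $\mu_u(\theta(u)-\theta')$ takes values in $U$, whence $\theta(u)=\theta'$. Then $\mu_v\theta=\mu_v\theta'$, and so $\theta(u)=\theta$. This holds for every $u$ which is free over $U$, and by Step 1 such a $u$ exists. Applying it to $u+w$ and to $u$, we obtain
$$x_dw=x_d(u+w)-x_du=\mu_{u+w}\theta-\mu_u\theta=\mu_w\theta.$$

\smallskip
Let $\theta_1, \dots, \theta_{d-1}\in eQe$ be the coordinates of $\theta$. Taking $w=qe$ in Step 3 gives $x_dqe-\sum_{i<d}x_iq\theta_i=0$ for all $q\in Q$. By Lemma~\ref{L-density} we get $e=0$, a contradiction.
\end{proof}

To pass from small tiles to a tiling, we enlarge $E$ while preserving an inequality of Hall type for every subspace of $F$. The quadratic term in the inequality ensures that only finitely many subspaces need attention at each stage, even when $K$ is infinite.

\begin{proof}[Proof of Theorem~\ref{T-tiling}]
Put $\tau=(1-\varepsilon)/d$ and $c=\varepsilon/d^2$. For $E\in \cL(Q)$ and a subspace $G$ of $F$ of dimension $k$, put
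$$\sigma_E(G)=\dim_Q(GQ+FE)-\tau k-ck^2-(d-k)\dim_QE.$$
Call $E$ {\it admissible} if $\dim_QE\le \tau$ and $\sigma_E(G)\ge 0$ for all $G$. Since $\tau k+ck^2\le k/d$ for $0\le k\le d$ and $F$ is balanced, the zero ideal is admissible. By Proposition~\ref{P-dimension}.(3), the supremum of a chain of admissible right ideals is admissible. Zorn's lemma gives a maximal admissible $E$. Write $t=\dim_QE$, $\sigma=\sigma_E$, and $U_G=GQ+FE$.

The inequality $\sigma(0)\ge 0$ says that $\dim_Q(FE)\ge dt$. As $FE$ is the image of $F\otimes_KE$, which has dimension $dt$, we see that $\sigma(0)=0$ and that $F\otimes_KE\rightarrow Q$ is injective. It remains to prove that $t=\tau$. Suppose that $t<\tau$.

Let $G$ and $G'$ be subspaces of $F$ of dimensions $k$ and $k'$, and put $m=\dim_K(G\cap G')$. We have $U_{G+G'}=U_G+U_{G'}$ and $U_{G\cap G'}\subseteq U_G\cap U_{G'}$. Therefore
\begin{align*}
\sigma(G)+\sigma(G')&\ge \sigma(G+G')+\sigma(G\cap G')+c\big((k+k'-m)^2+m^2-k^2-k'^2\big)\\
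&\ge 2c(k-m)(k'-m).
\end{align*}
If neither of $G$ and $G'$ contains the other, the last expression is at least $2c$. Hence the subspaces $G$ with $\sigma(G)<c$ form a chain, and there are at most $d+1$ of them. Call $G$ {\it tight} if $\sigma(G)=0$. We conclude that there are only finitely many tight subspaces, and that there is some $\eta>0$ with $\sigma(G)\ge \eta$ for all other $G$.

Let $G$ be tight, of dimension $k$. If some $f\in F\setminus G$ belonged to $U_G$, then we would have $U_{G+Kf}=U_G$ and
$$\sigma(G+Kf)=\sigma(G)-\tau-c(2k+1)+t<0,$$
which is impossible. Thus $F\cap U_G=G$. Choose an idempotent $p_G\in Q$ with $U_G=(1-p_G)Q$. Left multiplication by $p_G$ has kernel $U_G$, so $\dim_K(p_GF)=d-k$.

Let $X$ be the sum of the spaces $p_GF$ over all tight $G$. It is finite-dimensional, and it is nonzero because $0$ is tight. By Lemma~\ref{L-local} there is a nonzero $E'\in \cL(Q)$ such that $X\otimes_KE'\rightarrow Q$ is injective. Shrinking $E'$, we may assume that $t'=\dim_QE'$ satisfies $0<t'\le \min(\eta/d, \tau-t)$. Put $E''=E+E'$. Then $\dim_QE''\le t+t'\le \tau$.

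If $G$ is tight, of dimension $k$, then
\begin{align} \label{E-increase}
\dim_Q(GQ+FE'')=\dim_QU_G+\dim_Q(p_GFE')=\dim_QU_G+(d-k)t',
\end{align}
whence $\sigma_{E''}(G)\ge \sigma(G)=0$. If $G$ is not tight, then $\sigma_{E''}(G)\ge \sigma(G)-dt'\ge 0$. Thus $E''$ is admissible. Taking $G=0$ in \eqref{E-increase} shows that $E''\neq E$. This contradicts the maximality of $E$.
\end{proof}

\section{Uniqueness of the amenable continuous factor} \label{S-main}

In this section we define amenability for continuous factors and prove our main result, Theorem~\ref{T-main}. As before, $Q$ is a continuous factor with center $K$, and $\partial$ is computed over $K$.

An element $y$ of a ring is a {\it group inverse} of $x$ if $xy=yx$, $xyx=x$ and $yxy=y$. In that case $x=y^2x^3=x^3y^2$ and $y=y^2x^3y^2$, so that for every $z$ we have
\begin{align} \label{E-group inverse}
xzx-y=y^2(x^3zx^3-x^3)y^2.
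\end{align}
We say that a subalgebra $P$ of $Q$ is {\it closed under group inverses} if it contains every $y\in Q$ which is a group inverse of an element of $P$.

\begin{definition} \label{D-amenable}
A subset $S$ of $Q$ {\it generates} $Q$ if $Q$ is the only closed $K$-subalgebra which contains $S$ and is closed under group inverses. We say that $Q$ is {\it amenable} if there are a subset $S$ generating $Q$ and a sequence $\{F_n\}$ of balanced subspaces of $Q$ such that $\partial(s, F_n)\to 0$ for every $s\in S$.
\end{definition}

\begin{theorem} \label{T-main}
A continuous factor $Q$ with center $K$ is amenable if and only if $Q\cong \cM_K$ as $K$-algebras.
\end{theorem}

The point is that a tiling by $F$ turns the linear operators on $F$ into elements of $Q$. For $s\in Q$ put $F_s=\{f\in F: sf\in F\}$. This is the kernel of the map $F\rightarrow (sF+F)/F$ induced by $s$, so $\dim_KF_s=(1-\partial(s, F))\dim_KF$.

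\begin{lemma} \label{L-matrix}
Let $F$ be a balanced subspace of $Q$ and let $0<\varepsilon<1$. There is a $K$-algebra homomorphism $\pi: \End_K(F)\rightarrow Q$ with the following property. If $s\in Q$ and $a\in \End_K(F)$ satisfy $a(f)=sf$ for all $f\in F_s$, then
$$\rk(s-\pi(a))\le \partial(s, F)+\varepsilon.$$
In particular, every $s\in Q$ is within distance $\partial(s, F)+\varepsilon$ of the image of $\pi$.
\end{lemma}
\begin{proof} Put $d=\dim_KF$ and take $E$ as in Theorem~\ref{T-tiling}. A complement of $FE$ in $Q$ has dimension $\varepsilon$. By Proposition~\ref{P-dimension} it is isomorphic to $F\otimes_KE_1$ for a finitely generated projective module $E_1$ of dimension $\varepsilon/d$. Thus the multiplication map on $F\otimes_KE$ extends to an isomorphism of $Q$-modules
$$\Phi: F\otimes_K(E\oplus E_1)\rightarrow Q.$$
Identify $\End_Q(Q)$ with $Q$ acting by left multiplication, and put $\pi(a)=\Phi(a\otimes 1)\Phi^{-1}$. Then $\pi$ is a $K$-algebra homomorphism, and $\pi(a)fy=a(f)y$ for all $f\in F$ and $y\in E$.

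For $s$ and $a$ as in the statement, $s-\pi(a)$ annihilates $F_sE$. Hence
$$\rk(s-\pi(a))\le 1-\dim_Q(F_sE)=1-(1-\partial(s, F))(1-\varepsilon)\le \partial(s, F)+\varepsilon.$$
The last assertion holds since any linear map $F_s\rightarrow F$ extends to $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-main}]
The set $S=\bigcup_mM_{2^m}(K)$ is dense in $\cM_K$. The column spaces $K^{(2^n)}$ of Example~\ref{E-column} are balanced, and $\partial(s, K^{(2^n)})=0$ for $s\in M_{2^m}(K)$ and $n\ge m$. Thus $\cM_K$ is amenable. Isomorphisms of continuous factors preserve the rank function, so the ``if'' part follows.

Now let $Q$ be amenable, and take $S$ and $\{F_n\}$ as in Definition~\ref{D-amenable}. Apply Lemma~\ref{L-matrix} to $F_n$ with $\varepsilon=1/(n+1)$, and let $N_n$ be the image of the resulting homomorphism. Then $N_n$ is isomorphic to a full matrix algebra over $K$. Put
$$P=\Big\{x\in Q: \lim_{n\to \infty}\inf_{x'\in N_n}\rk(x-x')=0\Big\}.$$
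By \eqref{E-product} this is a $K$-subalgebra. It is clearly closed, and it contains $S$ by Lemma~\ref{L-matrix}.

We claim that $P$ is closed under group inverses. Let $y\in Q$ be a group inverse of $x\in P$. Take $x_n\in N_n$ such that $\delta_n=\rk(x-x_n)\to 0$. Since $N_n$ is regular, there is some $z_n\in N_n$ with $x_n^3z_nx_n^3=x_n^3$. From \eqref{E-product} we get $\rk(x^3z_nx^3-x^3)\le 9\delta_n$. Then \eqref{E-group inverse} gives $\rk(xz_nx-y)\le 9\delta_n$, whence
$$\rk(x_nz_nx_n-y)\le 11\delta_n\to 0.$$
As $x_nz_nx_n\in N_n$, the claim follows.

Since $S$ generates $Q$, we have $P=Q$. Thus each finite subset of $Q$ is approximated arbitrarily well by elements of $N_n$ once $n$ is large. Moreover, the subalgebra generated by $\bigcup_nN_n$ is dense and has countable dimension. Theorem~\ref{T-AC} now gives $Q\cong \cM_K$.
\end{proof}

\section{Continuous geometries over amenable division rings} \label{S-division}

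In this section we classify the geometries $\CG(D)$ for amenable $D$. We say that a division ring is {\it countably generated} if it is generated, as a division ring, by its center and a countable set.

\begin{theorem} \label{T-division}
Let $D$ be a countably generated amenable division ring with center $K$. Then $\cM_D\cong \cM_K$ as $K$-algebras.
\end{theorem}

In examples amenability is usually known over a ground field, which may be smaller than the center. The following lemma closes this gap. Its proof is a linear form of Namioka's level set argument \cite{Namioka}.

\begin{lemma} \label{L-base change}
Let $D$ be a division ring with center $K$. If $D$ is amenable over a subfield $k$ of $K$, then it is amenable over $K$.
\end{lemma}
\begin{proof} Let $F$ be a finite-dimensional $k$-subspace of $D$ and let $\lambda>0$. For finite-dimensional $K$-subspaces $W$ of $D$ put
$$h_F(W)=\dim_k(F\cap W)-\lambda\dim_KW.$$
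This function attains its maximum, and every maximizer is contained in $KF$. It satisfies $h_F(W+W')+h_F(W\cap W')\ge h_F(W)+h_F(W')$.

Let $F'\subseteq F$ be a $k$-subspace, and let $W$ and $W'$ maximize $h_F$ and $h_{F'}$ respectively. The function $h_F-h_{F'}$ is increasing, being the dimension of the image of $F\cap W$ in $F/F'$. Thus
$$h_F(W+W')-h_F(W)\ge h_{F'}(W+W')-h_{F'}(W)\ge h_{F'}(W')-h_{F'}(W\cap W')\ge 0,$$
so $W+W'$ maximizes $h_F$. The case $F'=F$ shows that $h_F$ has a largest maximizer $W_\lambda(F)$, and the general case shows that $W_\lambda(F')\subseteq W_\lambda(F)$. Also $W_\lambda(aF)=aW_\lambda(F)$ for nonzero $a\in D$, since left multiplication by $a$ is a $K$-linear bijection of $D$.

As a function of $\lambda$, the maximum of $h_F$ is the maximum of finitely many affine functions. It tends to $\dim_kF$ as $\lambda\to 0$ and vanishes for large $\lambda$. Its derivative is $-\dim_KW_\lambda(F)$ outside a finite set. Therefore
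\begin{align} \label{E-coarea}
\int_0^\infty \dim_KW_\lambda(F)\, d\lambda=\dim_kF.
\end{align}

Let $\Sigma\subseteq D$ be finite and let $\varepsilon>0$. Choose a nonzero $F$ such that $F^+=F+\Sigma F$ satisfies $\dim_kF^+\le (1+\varepsilon)\dim_kF$. Applying \eqref{E-coarea} to $F$ and $F^+$, we find some $\lambda$ for which $W=W_\lambda(F)$ is nonzero and $\dim_KW_\lambda(F^+)\le (1+\varepsilon)\dim_KW$. Since $W+\Sigma W\subseteq W_\lambda(F^+)$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-division}]
By Lemma~\ref{L-base change} there are nonzero finite-dimensional $K$-subspaces $F_n$ of $D$ such that $\partial(a, F_n)\to 0$ for all $a$ in a countable set generating $D$ over $K$. By Lemma~\ref{L-Folner} this holds for all $a\in D$.

The continuous factor $\cM_D$ has center $K$ by Lemma~\ref{L-center}, and its subspaces $F_n^{(2^n)}$ are balanced by Example~\ref{E-column}. Let $s\in M_{2^m}(D)$, and let $\Sigma$ be the set of entries of $s$. For $n\ge m$ the nonzero entries of the image of $s$ in $M_{2^n}(D)$ lie in $\Sigma$, so $sF_n^{(2^n)}\subseteq (F_n+\Sigma F_n)^{(2^n)}$. Hence
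$$\partial\big(s, F_n^{(2^n)}\big)\le \sum_{a\in \Sigma}\partial(a, F_n)\to 0.$$
Since $\bigcup_mM_{2^m}(D)$ is dense, $\cM_D$ is amenable. Now apply Theorem~\ref{T-main}.
\end{proof}

\begin{corollary} \label{C-geometry}
For countably generated amenable division rings $D$ and $D'$, the following are equivalent:
\begin{enumerate}
\item the lattices $\CG(D)$ and $\CG(D')$ are isomorphic;
\item the rings $\cM_D$ and $\cM_{D'}$ are isomorphic;
\item the centers of $D$ and $D'$ are isomorphic.
\end{enumerate}
\end{corollary}
\begin{proof} (2)$\Rightarrow$(1) is clear. A regular ring which is an $n\times n$ matrix ring for some $n\ge 3$ is determined among regular rings by its lattice of principal right ideals \cite[Part II, Chapter IV]{vN60}. This gives (1)$\Rightarrow$(2). Lemma~\ref{L-center} gives (2)$\Rightarrow$(3), and Theorem~\ref{T-division} gives (3)$\Rightarrow$(2).
\end{proof}

\begin{example} \label{E-division}
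Let $A$ be an Ore domain of countable dimension over a field $k$ which is amenable over $k$. Its division ring of fractions is countably generated, and is amenable by Lemma~\ref{L-Folner}. Thus Theorem~\ref{T-division} applies in the following cases.
\begin{enumerate}
\item $A$ is a finitely generated domain of subexponential growth. Such a domain is Ore, and suitable powers of a generating subspace containing $1$ witness amenability. This covers the enveloping algebras of finite-dimensional Lie algebras and the quantum tori.
\item As a special case, $A$ is the $n$-th Weyl algebra over a field $k$ of characteristic zero. The resulting Weyl skew fields $D_n(k)$ have center $k$ and are pairwise nonisomorphic over $k$ \cite{GK}. Nevertheless $\CG(D_n(k))\cong \CG(k)$ for all $n$.
\item $A=k\Gamma$ for a countable torsion-free elementary amenable group $\Gamma$. This is an Ore domain \cite{KLM}, and the spans of F{\o}lner sets witness amenability.
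\end{enumerate}
\end{example}

\begin{remark} \label{R-explicit}
For elements of $D$ itself the approximating matrices can be written down without Theorem~\ref{T-tiling}. Let $f_1, \dots, f_d$ be a basis of a $K$-subspace $F$ of $D$. By Lemma~\ref{L-density} the rows $(f_1t, \dots, f_dt)$, for $t\in D$, span $D^d$ as a left vector space. Let $u\in M_d(D)$ be an invertible matrix made of such rows. Given $s\in D$, let $a\in M_d(K)$ be the matrix of an operator on $F$ which agrees with $s$ on $F_s$. Then $su-ua$ annihilates the coordinate vectors of the elements of $F_s$. Thus $u^{-1}su-a$ has normalized rank at most $\partial(s, F)$.
\end{remark}

Lemma~\ref{L-matrix} also yields uniqueness of embeddings. For approximate representations in matrix algebras over $K$, the corresponding statement is due to Bachner \cite{Bachner}.

\begin{corollary} \label{C-conjugate}
Let $Q$ be any continuous factor with center $K$, let $D$ be a division algebra which is amenable over $K$, and let $\varphi_1, \varphi_2: D\rightarrow Q$ be $K$-algebra homomorphisms. For every finite $\Sigma\subseteq D$ and $0<\varepsilon<1$ there is an invertible $u\in Q$ with $\rk(u\varphi_1(s)u^{-1}-\varphi_2(s))\le 4\varepsilon$ for all $s\in \Sigma$.
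\end{corollary}
\begin{proof} Take $F\subseteq D$ with $\partial(s, F)\le \varepsilon$ for all $s\in \Sigma$, and take $a_s\in \End_K(F)$ agreeing with $s$ on $F_s$. The spaces $\varphi_i(F)$ are balanced by Example~\ref{E-invertible}. Identifying them with $F$, we get from Lemma~\ref{L-matrix} homomorphisms $\pi_i: \End_K(F)\rightarrow Q$ with $\rk(\varphi_i(s)-\pi_i(a_s))\le 2\varepsilon$. For a minimal idempotent $e$ of $\End_K(F)$, the modules $\pi_1(e)Q$ and $\pi_2(e)Q$ have the same dimension and so are isomorphic. Hence $\pi_1$ and $\pi_2$ are conjugate by an invertible element of $Q$.
\end{proof}

\section{Continuous rings of amenable groups} \label{S-group}

In this section $\Gamma$ is a countably infinite group, and we identify its continuous ring when $\Gamma$ is amenable and {\it ICC}, i.e.\ every nontrivial element has an infinite conjugacy class.

Let $\cN(\Gamma)$ be the von Neumann algebra generated by the left regular representation on $\ell^2(\Gamma)$, let $\tr$ be its canonical trace, and let $\cU(\Gamma)$ be its algebra of affiliated operators \cite[Chapter 8]{Luck}. The ring $\cU(\Gamma)$ is regular. It is complete for the rank function which assigns to an operator the trace of its range projection, and its involution is isometric. There is a smallest regular $*$-subalgebra $\cR(\Gamma)$ of $\cU(\Gamma)$ containing $\Cb\Gamma$. Its closure $c(\Gamma)$ is the {\it continuous ring} of $\Gamma$ \cite{LS, Elek16}.

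\begin{theorem} \label{T-group}
Let $\Gamma$ be a countable amenable ICC group. Then either $c(\Gamma)$ is simple Artinian, or $c(\Gamma)\cong \cM_\Cb$ as $\Cb$-algebras. If $\Gamma$ has finite subgroups of arbitrarily large order, then $c(\Gamma)\cong \cM_\Cb$.
\end{theorem}

The balance condition is supplied by the following standard uncertainty inequality.

\begin{lemma} \label{L-uncertainty}
Let $T$ be a nonempty finite subset of $\Gamma$, let $G$ be a subspace of its span $\Cb T$, and let $p\in \cN(\Gamma)$ be the projection with $G\,\cU(\Gamma)=p\,\cU(\Gamma)$. Then $\tr(p)\ge \dim_\Cb G/|T|$.
\end{lemma}
\begin{proof} View $G$ as a subspace of $\ell^2(T)\subseteq \ell^2(\Gamma)$, and let $p_G$ be the orthogonal projection onto it. We have $pf=f$ for all $f\in G$, so $p_G\le p$. Since $p$ commutes with right translations, $\langle p\delta_t, \delta_t\rangle=\tr(p)$ for every $t\in \Gamma$. Thus
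$$\dim_\Cb G=\sum_{t\in T}\langle p_G\delta_t, \delta_t\rangle\le \sum_{t\in T}\langle p\delta_t, \delta_t\rangle=|T|\,\tr(p).$$
\end{proof}

\begin{lemma} \label{L-generate}
Let $P$ be a closed $\Cb$-subalgebra of $c(\Gamma)$ which contains $\Gamma$ and is closed under group inverses. Then $P=c(\Gamma)$.
\end{lemma}
\begin{proof} The set $P_0=P\cap P^*$ is a $*$-subalgebra containing $\Cb\Gamma$. Let $a\in P_0$ and put $x=a^*a$. By functional calculus $x$ has a self-adjoint group inverse $y$ in $\cU(\Gamma)$, and $yx$ is the support projection of $x$. Since $c(\Gamma)$ is regular, there is some $z\in c(\Gamma)$ with $x^3zx^3=x^3$. Then $y=xzx\in c(\Gamma)$ by \eqref{E-group inverse}. Hence $y\in P$, and so $y\in P_0$. As $a(ya^*)a=a$, the algebra $P_0$ is regular. It follows that $\cR(\Gamma)\subseteq P$, and $P$ is closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-group}]
Put $Q=c(\Gamma)$. This is a complete regular ring. If $z\in Q$ is central, then $z$ is fixed under conjugation by $\Gamma$. Hence so are the partial isometry in its polar decomposition and the spectral projections of $|z|$. Since $\Gamma$ is ICC, $\cN(\Gamma)$ is a factor, and therefore $z$ is a scalar. Thus $Q$ has center $\Cb$, and so it is simple.

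Assume that $Q$ is not Artinian. Then it is a continuous factor, and it is generated by $\Gamma$ by Lemma~\ref{L-generate}. Let $\{T_n\}$ be a left F{\o}lner sequence of $\Gamma$ and put $F_n=\Cb T_n$. For every $s\in \Gamma$ we have
$$\partial(s, F_n)=\frac{|sT_n\setminus T_n|}{|T_n|}\to 0.$$
Let $G$ be a subspace of $F_n$ and write $GQ=eQ$. Then $G\,\cU(\Gamma)=e\,\cU(\Gamma)$, so Lemma~\ref{L-uncertainty} gives $\dim_Q(GQ)=\rk(e)\ge \dim_\Cb G/|T_n|$. Thus each $F_n$ is balanced. Hence $Q$ is amenable, and $Q\cong \cM_\Cb$ by Theorem~\ref{T-main}.

Finally, each finite subgroup $H$ of $\Gamma$ gives the idempotent $|H|^{-1}\sum_{h\in H}h$, of rank $1/|H|$. A rank function on a simple Artinian ring takes only finitely many values. So $Q$ is not Artinian if the orders $|H|$ are unbounded.
\end{proof}

\begin{example} \label{E-group}
One has $c(\Gamma)\cong \cM_\Cb$ for each of the following groups:
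\begin{enumerate}
\item the wreath products $\Lambda\wr H$ with $\Lambda$ a nontrivial finite group and $H$ a countably infinite amenable group, the case $\Lambda=\Zb/2\Zb$ being Elek's theorem \cite{Elek16};
\item the first Grigorchuk group;
\item the commutator subgroups of the topological full groups of Cantor minimal systems, which are simple and amenable \cite{JM} and contain arbitrarily large alternating groups.
\end{enumerate}
\end{example}

Theorem~\ref{T-main} characterizes $\cM_K$ among all continuous factors. However, it does not say that every generating set of $\cM_K$ has a F{\o}lner sequence, and we have not been able to decide whether the converses of Theorems~\ref{T-division} and \ref{T-group} hold.

\begin{question} \label{Q-converse}
If $D$ is a division ring with center $K$ and $\cM_D\cong \cM_K$, must $D$ be amenable? If $c(\Gamma)\cong \cM_\Cb$ as $\Cb$-algebras, must $\Gamma$ be amenable?
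\end{question}

\end{document}
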